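\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\w}{\omega}
\newcommand{\IN}{\mathbb N}
\newcommand{\IR}{\mathbb R}
\newcommand{\IF}{\mathbb F}
\newcommand{\RP}{\mathbb R\mathrm P}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\asdim}{\mathrm{asdim}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title[Weak infinite-dimensionality, property C, and Higson coronas]{On weakly infinite-dimensional compacta without property C and the topology of Higson coronas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{03E50, 54D35, 54E35, 54F45, 55M10, 55S10}
\keywords{Weakly infinite-dimensional space, property C, Higson corona, asymptotic dimension, Steenrod square}

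\begin{document}
\begin{abstract}
We construct a weakly infinite-dimensional metrizable compactum without property C, which answers a question of Addis and Gresham. It follows that a hereditarily infinite-dimensional continuum can be weakly infinite-dimensional. The same method yields proper metric spaces $X,Y$ with $\asdim(X)=1$ and $\asdim(Y)=\infty$ whose Higson coronas are homeomorphic under CH. So ZFC does not prove that the topology of the corona determines the asymptotic dimension, although by a theorem of Banakh, Chervak and Zdomskyy it always detects asymptotic dimension zero.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to show that covers with a bounded number of elements do not suffice to measure infinite-dimensional spaces, either in topology or in coarse geometry. Our point of departure is the question, treated in \cite[\S3]{BCZ}, of what the Higson corona knows about the asymptotic dimension. The corona is built from finite covers of a space, whereas the asymptotic dimension involves covers of any size. A similar discrepancy separates the two main notions of a small infinite-dimensional compactum, and we begin with this older problem.

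A {\em compactum} is a compact metrizable space. A closed set $L\subset Z$ is a {\em partition} between sets $A,B\subset Z$ if $Z\setminus L$ is the union of two disjoint open sets containing $A$ and $B$, respectively. A compactum $Z$ is {\em weakly infinite-dimensional} if for every sequence $(A_l,B_l)_{l\in\w}$ of pairs of disjoint closed sets there are partitions $L_l$ between $A_l$ and $B_l$ with $\bigcap_lL_l=\emptyset$. Otherwise $Z$ is {\em strongly infinite-dimensional}.

Call a sequence $(\U_l)$ of open covers of $Z$ {\em inessential} if there are disjoint families $\V_l$ of open sets such that each member of $\V_l$ lies in a member of $\U_l$ and $\bigcup_l\V_l$ covers $Z$. A compactum has {\em property C} if every sequence of its open covers is inessential, see \cite{Hav}, \cite{AG}. Weak infinite-dimensionality amounts to the same requirement for covers with two elements. Here two can be replaced by any fixed number $m\ge2$, see Lemma~\ref{l:m}.

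Addis and Gresham \cite{AG} showed that countable-dimensional compacta have property C and that property C implies weak infinite-dimensionality. The compactum with which R.~Pol \cite{Pol81} solved Alexandroff's problem shows that the first implication cannot be reversed. Whether the second can be reversed is one of the basic questions of the theory, see \cite{AG}, \cite{Pol90}, \cite[\S6.3]{Eng}, \cite{Fed}. A counterexample was announced by Borst in the preprint \cite{Bor}. We have not seen that preprint and know of no published version of it. Our principal result is the following.

\begin{theorem}\label{main}
There is a weakly infinite-dimensional compactum $Z$ without property C. Moreover:
\begin{enumerate}
\item for each pair $(A_0,B_0)$ of disjoint closed subsets of $Z$ there is $n\in\IN$ such that for any further such pairs $(A_1,B_1),\dots,(A_n,B_n)$ there are partitions $L_l$ between $A_l$ and $B_l$ with $L_0\cap\dots\cap L_n=\emptyset$;
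\item there are \v Cech classes $\alpha_l\in H^1(Z;\IF_2)$, $l\in\IN$, such that $\alpha_1\cdots\alpha_m\ne0$ for every $m\in\IN$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{s:main}. An infinite-dimensional compactum is {\em hereditarily infinite-dimensional} if all its closed subsets of positive dimension are infinite-dimensional. Such compacta were discovered by Henderson \cite{Hen}. The question whether they must be strongly infinite-dimensional goes back to Yohe \cite{Yohe}, see also \cite{Pol90}. In Section~\ref{s:cor} we deduce the negative answer.

\begin{corollary}\label{cor}
There is a hereditarily infinite-dimensional continuum which is weakly infinite-dimensional.
\end{corollary}

Now we return to coarse geometry. Let $X$ be an unbounded {\em proper} metric space, which means that its closed balls are compact. A function $\varphi:X\to\IR$ is {\em slowly oscillating} if for every $R<\infty$ the diameter of $\varphi(B_R(x))$ tends to zero as $x\to\infty$. The {\em Higson corona} $\check X$ is the remainder of the compactification of $X$ determined by the bounded continuous slowly oscillating functions. The {\em asymptotic dimension} $\asdim(X)$ is the least $n$ such that for every $R<\infty$ there is a uniformly bounded cover of $X$ with each $R$-ball meeting at most $n+1$ of its members. It is infinite if no such $n$ exists. The following facts are proved in \cite{DKU}, \cite{Dra} and in \cite[\S3]{BCZ}, respectively.

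\begin{theorem}\label{t:known}
Let $X$ be an unbounded proper metric space.
\begin{enumerate}
\item If $\asdim(X)<\infty$, then $\dim(\check X)=\asdim(X)$.
\item If $\dim(\check X)=0$, then $\asdim(X)=0$.
\end{enumerate}
\end{theorem}

How much more the corona remembers depends on set theory. Under CH all unbounded separable metric spaces of asymptotic dimension zero have homeomorphic coronas \cite{Prot}, and this fails under $\mathfrak u<\mathfrak d$ \cite{BCZ}. Under CH there are also coarsely inequivalent spaces of asymptotic dimension one with homeomorphic coronas \cite{BF}. On the other hand, under OCA and $\mathrm{MA}_{\aleph_1}$ the corona determines a uniformly locally finite space up to coarse equivalence \cite{Vig}. In the CH results just quoted, the spaces with a common corona have the same asymptotic dimension. We show that the dimension can be lost too.

\begin{theorem}\label{t:corona}
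There are proper metric spaces $X,Y$ such that
$$\asdim(X)=1,\qquad \asdim(Y)=\infty,\qquad \dim(\check X)=\dim(\check Y)=1,$$
and under CH the coronas $\check X$ and $\check Y$ are homeomorphic.
\end{theorem}

This is proved in Section~\ref{s:corona}. In particular, the equality asked for in \cite[\S10, Problem 1]{Dra} fails for $Y$, and under CH it cannot be repaired by replacing $\dim$ with any other topological invariant. By Theorem~\ref{t:known}, the number $1$ cannot be lowered to $0$, and $\infty$ cannot be replaced by a finite number greater than $1$.

Both constructions delete many preimages of points under maps to Euclidean spaces from a projective space, or from a product of projective spaces. The top Steenrod squares vanish on a cohomology class supported on such a preimage. Since the squares are additive, we obtain bounds on the loss of cohomology that do not depend on the number of deleted sets. Related ideas have appeared before. Guth \cite{Guth} used projective spaces to separate Uryson width from the existence of Lipschitz maps onto spheres, and Dydak and Walsh \cite{DW} brought the Sullivan conjecture into dimension theory. Our bookkeeping is a finite version of the nilpotent filtration of unstable modules \cite{Sch}. The device of assigning different tasks to different level sets of one function comes from \cite{RSW}.

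Our construction gives no uniform bound on the cardinalities of balls in $X$ and $Y$, which leaves the following question.

\begin{problem}
Is it consistent that two uniformly locally finite metric spaces of different asymptotic dimensions have homeomorphic coronas?
\end{problem}

\section{Preliminaries}

Here we fix the terminology and record a few elementary facts. Cohomology has coefficients in $\IF_2$. It is \v Cech cohomology for compacta and singular cohomology for manifolds; the two agree on polyhedra. A {\em graph} is a compact polyhedron of dimension $\le1$, possibly disconnected.

The first lemma is not needed in the proofs and may well be known. It shows that the covers witnessing Theorem~\ref{main} must have unbounded size.

\begin{lemma}\label{l:m}
In a weakly infinite-dimensional compactum $Z$, every sequence of open covers of bounded cardinality is inessential.
\end{lemma}

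\begin{proof}
For two-element covers, take partitions between the complements of the two elements. We pass from $m$ to $2m$ elements. Let $\U_l=\{U_l^{a,b}:1\le a\le m,\ b\in\{0,1\}\}$, and split the set of indices $l$ into infinite sets $E_t$, $t\in\IN$. For each $t$ the inductive assumption gives an open cover of $Z$ by sets $V^a_l\subset U_l^{a,0}\cup U_l^{a,1}$, $l\in E_t$, which are disjoint for fixed $l$. The two sets $O_t^b=\bigcup_{l\in E_t}\bigcup_a(V_l^a\cap U_l^{a,b})$ cover $Z$. So there is an open cover by sets $W_t^b\subset O_t^b$ with $W_t^0\cap W_t^1=\emptyset$. For $l\in E_t$ let $\V_l$ consist of the sets $V_l^a\cap U_l^{a,b}\cap W_t^b$.
\end{proof}

\begin{lemma}\label{l:cup}
Let $Z$ be a compactum and, for $1\le l\le m$, let $\alpha_l\in H^1(Z)$ be the pullback of the generator under a map $\pi_l:Z\to\RP^{N_l}$. Suppose that $Z$ is covered by $\V_1\cup\dots\cup\V_m$, where $\V_l$ is a disjoint family of open sets, each mapped by $\pi_l$ into an affine chart. Then $\alpha_1\cdots\alpha_m=0$.
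\end{lemma}

\begin{proof}
Choose closed sets $Z_l\subset\bigcup\V_l$ covering $Z$. Each $Z_l$ is a finite disjoint union of compact sets mapped into contractible charts. So $\alpha_l$ lifts to $H^1(Z,Z_l)$, and the product lifts to $H^m(Z,Z)=0$.
\end{proof}

By a {\em module} we mean a $\mathbb Z$-graded $\IF_2$-vector space with linear operators $\Sq^i$ of degree $i$, for $i\ge0$. The cohomology of a pair is a module under the Steenrod squares, and the squares commute with all maps in the exact sequence of a triple and in the Mayer--Vietoris sequence. A module is {\em $n$-flat} if every homogeneous element $y$ satisfies
$$\Sq^iy=0\quad\mbox{for all }i>\deg y-n.$$
The cohomology of the product of any pair with $(D^n,\partial D^n)$ is $n$-flat. Indeed, if $\mu$ generates $H^n(D^n,\partial D^n)$, then $\Sq^i(z\times\mu)=\Sq^iz\times\mu$, and $\Sq^iz=0$ for $i>\deg z$. In particular, $H^*(M,M\setminus W)$ is $n$-flat if $W$ is a {\em framed} submanifold of codimension $n$ in a smooth manifold $M$. By this we mean that $W$ is a smooth submanifold, possibly empty, which is closed as a subset and has trivial normal bundle.

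A module $N$ {\em has type} $(n_1,\dots,n_L)$ if there are submodules $N=N^{(0)}\supset\dots\supset N^{(L)}=0$ such that each $N^{(t-1)}/N^{(t)}$ is $n_t$-flat. We write $v{}^\frown w$ for the concatenation of two types and $w-1$ for the result of subtracting $1$ from every entry of $w$. The next lemma is immediate from the definitions.

\begin{lemma}\label{l:type}
\begin{enumerate}
\item Submodules, quotients and direct sums of modules of type $w$ have type $w$.
\item If $N'\to N\to N''$ is exact, $N'$ has type $w$ and $N''$ has type $v$, then $N$ has type $v{}^\frown w$.
\item Lowering all degrees of a module of type $w$ by one gives a module of type $w-1$.
\end{enumerate}
\end{lemma}

Finitely many compact semialgebraic sets can be triangulated simultaneously, so excision and the Mayer--Vietoris sequence apply to them without restrictions. We say that a map $h:P\to\IR^n$ is {\em trivial over $T\subset\IR^n$ with respect to} sets $C_1,\dots,C_j\subset P$ if there is a homeomorphism $h^{-1}(T)\to T\times\Phi$ with first coordinate $h$ which carries each $C_i\cap h^{-1}(T)$ onto a set of the form $T\times\Phi_i$. We use the following consequence of Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR}.

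\begin{lemma}\label{l:hardt}
Let $h:P\to\IR^n$ be a continuous semialgebraic map and let $C_1,\dots,C_j\subset P$ be semialgebraic sets. Every nonempty open subset of $\IR^n$ contains a closed ball of positive radius over which $h$ is trivial with respect to $C_1,\dots,C_j$.
\end{lemma}

\section{Cohomology classes surviving the deletion of framed sets}

In this section we prove the two estimates on which the constructions rest. The first concerns tubes that are deleted one after another, each being thin relative to its predecessors.

Fix a sequence $(n_r)_{r\in\IN}$ of positive integers. A {\em system of tubes} in a compact semialgebraic set $P$ is a finite sequence of triples $(r_j,h_j,B_j)$. Here $r_j\in\IN$ is called the {\em colour} of the index $j$, the map $h_j:P\to\IR^{n_{r_j}}$ is continuous and semialgebraic, and $B_j\subset\IR^{n_{r_j}}$ is an open ball. We put $C_j=P\setminus h_j^{-1}(B_j)$ and require that
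\begin{itemize}
\item[(T1)] $h_j$ is trivial over $\bar B_j$ with respect to $C_1,\dots,C_{j-1}$;
\item[(T2)] the sets $h_j^{-1}(\bar B_j)$ of any given colour are pairwise disjoint.
\end{itemize}
The colours may occur in any order and any number of times.

\begin{lemma}\label{l:tubes}
For every system of tubes in $P$, the module $H^*(P,\bigcap_jC_j)$ has a type whose entries can be labelled by positive integers so that at most $2^r$ entries have label $r$, and each of these entries is at least $n_r-r$.
\end{lemma}

\begin{proof}
For closed semialgebraic sets $E,F\subset P$ write $H(E,F)=H^*(E,E\cap F)$. For a set $J$ of indices put $C_J=\bigcap_{j\in J}C_j$, with $C_\emptyset=P$. We say that a set {\em precedes} $J$ if it is obtained by finite unions and intersections from $\emptyset$, $P$ and the sets $C_i$ with $i$ smaller than all elements of $J$.

Let $R$ be the largest colour that occurs. Let $w_{R+1}$ be the empty type, and for $r=R,\dots,1$ put
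$$v_r=w_{r+1}{}^\frown(n_r),\qquad w_r=(v_r-1){}^\frown v_r.$$
The last entry $n_r$ of $v_r$ gives rise to $2^r$ entries of $w_1$, each at least $n_r-r$. We label them by $r$. So it suffices to prove the following claim and apply it with $r=1$, $E=P$ and $F=\emptyset$.

\begin{claim}
If all indices in $J$ have colours $\ge r$ and the sets $E,F$ precede $J$, then $H(E,F\cup C_J)$ has type $w_r$.
\end{claim}

We use downward induction on $r$. For $r=R+1$ the set $J$ is empty and the module is zero. Let $r\le R$, let $A$ be the set of indices in $J$ of colour $r$, and put $J'=J\setminus A$. We make two observations.

(i) By (T2) and excision, $H(E,F'\cup C_A)\cong\bigoplus_{a\in A}H(E,F'\cup C_a)$ for every closed semialgebraic set $F'$.

(ii) If $a\in A$ and $F'$ precedes $\{a\}$, then $H(E,F'\cup C_a)$ is $n_r$-flat. Indeed, by excision we may intersect the pair with $h_a^{-1}(\bar B_a)$. By (T1), the resulting pair is the product of $(\bar B_a,\partial B_a)$ and another pair.

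Since $C_J=C_A\cap C_{J'}$, we have the Mayer--Vietoris sequence
\begin{equation}\label{eq:mv}
H(E,F\cup C_A)\oplus H(E,F\cup C_{J'})\to H(E,F\cup C_J)\xrightarrow{\ \delta\ }H(E,F\cup C_{J'}\cup C_A),
\end{equation}
where $\delta$ raises degrees by one. By (i), (ii) and the inductive assumption, the left term has type $v_r$.

We show that the right term has type $v_r$ too. By (i), it suffices to consider $H(E,F\cup C_{J'}\cup C_a)$ for a single $a\in A$. Split $J'$ into $J^-=\{j\in J':j<a\}$ and $J^+=\{j\in J':j>a\}$. The triple
$$E\ \supset\ E\cap(F\cup C_{J^-}\cup C_a)\ \supset\ E\cap(F\cup C_{J'}\cup C_a)$$
gives, after an excision in the last term, the exact sequence
$$H(E,F\cup C_{J^-}\cup C_a)\to H(E,F\cup C_{J'}\cup C_a)\to H\big(E\cap C_{J^-},(F\cup C_a)\cup C_{J^+}\big).$$
Its left term is $n_r$-flat by (ii). Its right term has type $w_{r+1}$ by the inductive assumption, because $E\cap C_{J^-}$ and $F\cup C_a$ precede $J^+$. Hence its middle term has type $v_r$.

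Now Lemma~\ref{l:type}, applied to (\ref{eq:mv}), shows that $H(E,F\cup C_J)$ has type $(v_r-1){}^\frown v_r=w_r$.
\end{proof}

From now on we use the numbers
\begin{equation}\label{eq:numbers}
N_l=2^{2^l},\qquad n_r=r+1+N_1+\dots+N_r\qquad(l,r\in\IN).
\end{equation}
We regard $\RP^N$ as the real algebraic set of orthogonal projections of rank one in $\IR^{N+1}$ and put $P_m=\RP^{N_1}\times\dots\times\RP^{N_m}$. Then
$$H^*(P_m)=\IF_2[\alpha_1,\dots,\alpha_m]/(\alpha_1^{N_1+1},\dots,\alpha_m^{N_m+1}).$$

\begin{lemma}\label{l:survive}
For every system of tubes in $P_m$, the class $\alpha_1\cdots\alpha_m$ has nonzero restriction to $\bigcap_jC_j$.
\end{lemma}

\begin{proof}
We compute in the polynomial ring, where the total square of a monomial $\alpha^d=\alpha_1^{d_1}\cdots\alpha_m^{d_m}$ equals $\alpha^d\prod_l(1+\alpha_l)^{d_l}$. Order the exponent vectors by the lexicographic order $\preceq$.

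\begin{claim}\label{cl:lead}
Let $y\neq0$ be a homogeneous polynomial with least exponent vector $e$. Let $1\le s\le m$ and $i=\deg y-(e_1+\dots+e_s)$. Then $\Sq^iy$ is nonzero and its least exponent vector is $e'=(e_1,\dots,e_s,2e_{s+1},\dots,2e_m)$.
\end{claim}

To see this, consider a term $\alpha^{d+c}$ of $\Sq^i\alpha^d$, where $\alpha^d$ occurs in $y$. Then $e\preceq d$, $0\le c_l\le d_l$ and $\sum_lc_l=i$. Suppose that $d+c\preceq e'$. Since $e\preceq d\preceq d+c\preceq e'$, all four vectors have the same first $s$ coordinates. Hence $c_l=0$ for $l\le s$ and $\sum_{l>s}d_l=i$. This forces $c_l=d_l$ for $l>s$. Now $d+c\preceq e'$ gives $d\preceq e$, so $d=e$ and $d+c=e'$. This term has coefficient $1$, which proves the claim.

Let $N$ be the kernel of the restriction map $H^*(P_m)\to H^*(\bigcap_jC_j)$. It is a quotient of $H^*(P_m,\bigcap_jC_j)$, so it has a labelled type $(k_1,\dots,k_L)$ as in Lemma~\ref{l:tubes}. Let $N^{(0)}\supset\dots\supset N^{(L)}=0$ be the corresponding submodules. Assume that $y_0=\alpha_1\cdots\alpha_m$ represents an element of $N$.

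Define polynomials $y_1,\dots,y_L$ as follows. If the $t$-th entry has label $r$, then $y_t=\Sq^iy_{t-1}$, where $i$ is given by Claim~\ref{cl:lead} for $y=y_{t-1}$ and $s=\min\{r,m\}$. The $l$-th coordinate of the least exponent vector is doubled at this step if $r<l$, and is unchanged otherwise. So it is doubled at most $\sum_{r<l}2^r<2^l$ times in all, and never exceeds $N_l$. In particular, $y_L$ represents a nonzero element of $H^*(P_m)$.

On the other hand, at a step $t$ with label $r$ we have
$$\deg y_{t-1}-i\le N_1+\dots+N_r<n_r-r\le k_t.$$
As $N^{(t-1)}/N^{(t)}$ is $k_t$-flat, induction shows that $y_t$ represents an element of $N^{(t)}$. For $t=L$ this is a contradiction.
\end{proof}

The second estimate concerns submanifolds of codimension two that are deleted all at once. Its proof uses a simplicial resolution in the style of \cite{Vas}. The point is that the conclusion does not involve $m$.

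\begin{lemma}\label{l:generic}
Let $M$ be a smooth manifold without boundary and let $W_1,\dots,W_m\subset M$. Assume that for every nonempty $S\subset\{1,\dots,m\}$ the set $W_S=\bigcap_{j\in S}W_j$ is a framed submanifold of codimension $2|S|$. If $d\ge1$ and a class $x\in H^d(M)$ vanishes on $M\setminus\bigcup_jW_j$, then $x^{2^{d-1}}=0$.
\end{lemma}

\begin{proof}
Put $W=\bigcup_jW_j$ and $M'=M\times S^m$, and let $\mu$ generate $H^m(S^m)$. Let $\Delta\subset\IR^m\subset S^m$ be the simplex spanned by the basis vectors, and let $\Delta_S$ be its face corresponding to $S$. Consider the closed sets
$$T_s=\bigcup_{1\le|S|\le s}W_S\times\Delta_S\subset M',\qquad 0\le s\le m.$$
The class $x$ lifts to $H^d(M,M\setminus W)$ and $\mu$ lifts to $H^m(S^m,S^m\setminus\Delta)$. So $x\times\mu$ vanishes on $M'\setminus(W\times\Delta)$.

Both $W\times\Delta$ and its subset $T_m$ project properly onto $W$, with simplices as fibres. By the Vietoris--Begle theorem, the compactly supported cohomology of the pair $(W\times\Delta,T_m)$ is zero. By Alexander duality \cite[\S6.9]{Spa}, the inclusion $M'\setminus(W\times\Delta)\subset M'\setminus T_m$ then induces an isomorphism in cohomology. Therefore $x\times\mu$ vanishes on $M'\setminus T_m$.

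The set $T_s\setminus T_{s-1}$ is the disjoint union, over $|S|=s$, of the products of $W_S$ with the relative interior of $\Delta_S$. It is a framed submanifold of $M'\setminus T_{s-1}$ of codimension $2s+m-(s-1)=m+s+1$. Hence the kernel of the restriction
$$H^*(M'\setminus T_{s-1})\to H^*(M'\setminus T_s)$$
is $(m+s+1)$-flat. Suppose that $z\in H^*(M)$ is homogeneous and $z\times\mu$ vanishes on $M'\setminus T_s$. Flatness has two consequences:
\begin{itemize}
\item[(a)] if $s\ge\deg z$, then $z\times\mu=\Sq^0(z\times\mu)$ vanishes on $M'\setminus T_{s-1}$;
\item[(b)] in any case, $z^2\times\mu=\Sq^{\deg z}(z\times\mu)$ vanishes on $M'\setminus T_{s-1}$.
\end{itemize}
Descend from $s=m$ to $s=1$, using (a) while $s\ge d$ and (b) in the remaining steps, of which there are at most $d-1$. Since $T_0=\emptyset$, we obtain $x^{2^{d-1}}\times\mu=0$, and so $x^{2^{d-1}}=0$.
\end{proof}

\section{Towers of graphs and manifolds}

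In this section we prepare the pieces of the spaces in Theorem~\ref{t:corona}. For maps $f,g$ into a metric space, $\dist(f,g)$ denotes their uniform distance. Let $\alpha$ be the generator of $H^1(\RP^N)$. A {\em domain} is a compact smooth submanifold of $\RP^N$ of codimension zero, possibly with boundary.

\begin{lemma}\label{l:reduce}
Let $t\ge1$ and let $M$ be a domain with $\alpha^{t2^t}|M\ne0$. Let $h_1,\dots,h_m:M\to Q$ be continuous maps to a compact polyhedron of dimension $\le2$ with a compatible metric. Then there is a domain $M'\subset M$ with $\alpha^t|M'\ne0$ and the following property. If $\Lambda$ is the $1$-skeleton of a sufficiently fine triangulation of $M$, then there are continuous maps $\tau_j:M'\to\Lambda$ with $\dist(h_j\tau_j,h_j|M')\le1$ for all $j\le m$.
\end{lemma}

\begin{proof}
Triangulate $Q$ with mesh $\le\frac15$. By smooth approximation, change each $h_j$ to a continuous map $h_j'$ which is smooth on the preimages of the open triangles, without moving any value out of its open simplex. Let $M^\circ=M\setminus\partial M$.

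For $j=1,\dots,m$ in turn, use Sard's theorem to pick in each open triangle a common regular value of the restrictions of $h'_j$ to $M^\circ$ and to all the intersections $W_S$, $\emptyset\neq S\subset\{1,\dots,j-1\}$. Let $W_j\subset M^\circ$ be the preimage of the chosen points under $h_j'$. These sets satisfy the assumption of Lemma~\ref{l:generic}. Hence $\alpha^t$ does not vanish on $M^\circ\setminus\bigcup_jW_j$. It is then nonzero on some cycle, and so on some domain $M'\subset M^\circ\setminus\bigcup_jW_j$.

Fix $j$. Composing $h'_j|M'$ with the radial projections from the chosen points, we get a map $u$ from $M'$ to the $1$-skeleton of $Q$ with $\dist(u,h_j|M')\le\frac15$. The components of the $u$-preimages of the open stars of vertices form an open cover of $M'$. Its members are path-connected, their $h_j$-images have diameter $\le\frac45$, and each point lies in at most two of them. Take a finite subcover, let the graph $G$ be its nerve, and let $\kappa:M'\to G$ be a canonical map.

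Define $\sigma:G\to M'$ by sending each vertex to a point of the corresponding set, and each edge to a path in the union of the two corresponding sets. For every $x\in M'$, the points $x$ and $\sigma\kappa(x)$ lie in a common member of the cover. So $\dist(h_j\sigma\kappa,h_j|M')\le\frac45$. If the triangulation of $M$ is fine enough, then a simplicial approximation $\sigma':G\to\Lambda$ of $\sigma$ satisfies $\dist(h_j\sigma',h_j\sigma)\le\frac15$. Put $\tau_j=\sigma'\kappa$.
\end{proof}

Put $t_1=1$ and $t_{i+1}=t_i2^{t_i}$.

\begin{lemma}\label{l:tower}
For every $k\in\IN$ there are compact metric spaces $K_i,\Gamma_i$ and nonempty finite sets $R_i$ of $1$-Lipschitz surjections $K_i\to\Gamma_i$, $1\le i\le k$, together with $\frac12$-Lipschitz maps
$$K_1\xrightarrow{p}K_2\xrightarrow{p}\cdots\xrightarrow{p}K_k,\qquad \Gamma_1\xrightarrow{q}\Gamma_2\xrightarrow{q}\cdots\xrightarrow{q}\Gamma_k$$
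with $1$-dense images, such that:
\begin{enumerate}
\item for $1<i\le k$ the space $\Gamma_i$ has a finite cover by sets of diameter $\le1$ such that the $q$-image of each closed unit ball of $\Gamma_{i-1}$ meets at most two of them;
\item each $K_i$ contains a topological copy of a domain $M_i\subset\RP^{t_k}$ with $\alpha^{t_i}|M_i\ne0$, the maps $p$ restrict to inclusions $M_1\subset\dots\subset M_k=\RP^{t_k}$, and each subset of $M_k\subset K_k$ of diameter $\le2$ lies in an affine chart;
\item for $1<i\le k$, every $r\in R_i$ and every $1$-Lipschitz function $f:K_i\to[0,i]$ there are $r'\in R_{i-1}$ and a $1$-Lipschitz function $g:\Gamma_{i-1}\to[0,i]$ such that
$$\dist(qr',rp)\le1\quad\mbox{and}\quad\dist(gr',fp)\le2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed by downward induction on $i$ and maintain the following additional conditions: $\Gamma_i$ is a graph, $K_i$ is the topological sum of $M_i$ and a graph $L_i$, and every $r\in R_i$ has a continuous section $s_r:\Gamma_i\to L_i$.

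Let $\Gamma_k$ and $L_k$ be points, let $M_k=\RP^{t_k}$, and let $R_k$ consist of the constant map. Give $K_k$ a metric so large that the last requirement in (2) holds.

Suppose that level $i>1$ has been constructed. By the Arzel\`a--Ascoli theorem, the set of $1$-Lipschitz functions $K_i\to[0,i]$ has a finite $1$-dense subset $\F$. Apply Lemma~\ref{l:reduce} to the maps
$$(r,f)|M_i:M_i\to\Gamma_i\times[0,i],\qquad r\in R_i,\ f\in\F,$$
where the product carries the maximum metric. We obtain a domain $M_{i-1}\subset M_i$ with $\alpha^{t_{i-1}}|M_{i-1}\ne0$. Let $\Lambda\subset K_i$ be the union of $L_i$ and the $1$-skeleton of a sufficiently fine triangulation of $M_i$. Then $\Lambda$ is $1$-dense in $K_i$, and there are maps $\tau_{r,f}:M_{i-1}\to\Lambda$ such that
\begin{equation}\label{eq:tau}
\dist(r\tau_{r,f},r|M_{i-1})\le1\quad\mbox{and}\quad\dist(f\tau_{r,f},f|M_{i-1})\le1.
\end{equation}

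Give $R_i$ the discrete topology. Put $\Gamma_{i-1}=\Lambda\times R_i$ and $q(\lambda,r)=r(\lambda)$. The map $q$ is onto, since $r(L_i)=\Gamma_i$. For $r\in R_i$ define $p_r:\Gamma_{i-1}\to\Lambda$ by
$$p_r(\lambda,\tilde r)=\begin{cases}\lambda&\mbox{if }\tilde r=r,\\ s_r(\tilde r(\lambda))&\mbox{otherwise,}\end{cases}$$
and note that $rp_r=q$. Put $L_{i-1}=\Gamma_{i-1}\times R_i$ and $K_{i-1}=M_{i-1}\sqcup L_{i-1}$. Let $p:K_{i-1}\to K_i$ be the inclusion on $M_{i-1}$, and let $p(z,r)=p_r(z)$ on $L_{i-1}$. Then $p(L_{i-1})=\Lambda$, so the image of $p$ is $1$-dense.

For $(r,f)\in R_i\times\F$ put $g=fp_r$ and define $r':K_{i-1}\to\Gamma_{i-1}$ by
$$r'(y)=\begin{cases}z&\mbox{if }y=(z,r)\in\Gamma_{i-1}\times\{r\},\\ (p(y),r)&\mbox{if }y\in L_{i-1}\setminus(\Gamma_{i-1}\times\{r\}),\\ (\tau_{r,f}(y),r)&\mbox{if }y\in M_{i-1}.\end{cases}$$
This map is continuous and has the section $z\mapsto(z,r)$. Let $R_{i-1}$ be the set of all these maps $r'$.

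The composition $p_rr'$ equals $p$ on $L_{i-1}$ and equals $\tau_{r,f}$ on $M_{i-1}$. Since $qr'=rp_rr'$ and $gr'=fp_rr'$, the inequalities (\ref{eq:tau}) give $\dist(qr',rp)\le1$ and $\dist(gr',fp)\le1$. As $\F$ is $1$-dense, the inequalities in (3) follow.

It remains to choose the metrics. Finitely many continuous maps from a compactum to metric spaces can be given arbitrarily small Lipschitz constants by adding large multiples of the pulled back pseudometrics to a compatible metric. The graph $\Gamma_i$ has a finite closed cover by sets of diameter $\le1$, no three of which meet. There is $\eta>0$ such that each set of diameter $\le\eta$ meets at most two of them. First choose a metric on $\Gamma_{i-1}$ for which all the functions $g$ are $1$-Lipschitz and $q$ is $\frac12\min\{1,\eta\}$-Lipschitz. This ensures (1). Then choose a metric on $K_{i-1}$ for which $p$ and all $r'\in R_{i-1}$ are $\frac12$-Lipschitz.
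\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:main}

Let $N_l$ and $n_r$ be the numbers (\ref{eq:numbers}), and put $P_\infty=\prod_{l\in\IN}\RP^{N_l}$. By a {\em polynomial} on $P_\infty$ we mean a polynomial with rational coefficients in finitely many matrix coordinates of the factors. By the Stone--Weierstrass theorem, the polynomials are dense in $C(P_\infty)$. Enumerate them as $f_1,f_2,\dots$.

Let $(r_j,g_j)$, $j\in\IN$, enumerate all pairs $(r,g)$ in which $r\in\IN$ and $g$ is an $(n_r-1)$-tuple of polynomials. Put
$$h_j=(f_{r_j},g_j):P_\infty\to\IR^{n_{r_j}}.$$
Choose $m_1<m_2<\cdots$ so that $h_1,\dots,h_j$ factor through $P_{m_j}$. Fix pairwise disjoint nonempty open intervals $I_j\subset(-1,1)$, $j\in\IN$.

By induction on $j$ we choose open balls $B_j$ with
$$\bar B_j\subset I_j\times(-1,1)^{n_{r_j}-1}$$
such that the map $h_j$, considered on $P_{m_j}$, is trivial over $\bar B_j$ with respect to the sets $P_{m_j}\setminus h_i^{-1}(B_i)$, $i<j$. This is possible by Lemma~\ref{l:hardt}. Define
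$$Z=P_\infty\setminus\bigcup_{j\in\IN}h_j^{-1}(B_j).$$

First we check (1). Given $(A_0,B_0)$, find $r$ such that the polynomial $u_0=f_r$ is less than $-1$ on $A_0$ and greater than $1$ on $B_0$. Put $n=n_r-1$. Given $n$ further pairs, choose polynomials $u_1,\dots,u_n$ separating them in the same way. Then $(u_0,\dots,u_n)=h_j$ for some $j$. Let $(c_0,\dots,c_n)$ be the centre of the $j$-th ball. As $|c_l|<1$, the set $L_l=\{z\in Z:u_l(z)=c_l\}$ is a partition for the $l$-th pair. These partitions have empty intersection by the definition of $Z$. In particular, $Z$ is weakly infinite-dimensional.

Next we check (2). For each $j$ the triples $(r_i,h_i,B_i)$, $i\le j$, form a system of tubes in $P_{m_j}$. Indeed, (T1) persists when further factors are added to the product. Condition (T2) holds because $f_r$ maps distinct closed tubes of colour $r$ into disjoint intervals. Put $D_j=P_{m_j}\setminus\bigcup_{i\le j}h_i^{-1}(B_i)$. By Lemma~\ref{l:survive}, the class $\alpha_1\cdots\alpha_{m_j}$ is nonzero on $D_j$. Hence so is $\alpha_1\cdots\alpha_m$ for every $m\le m_j$. Since $Z$ is the inverse limit of the polyhedra $D_j$, the continuity of \v Cech cohomology gives $\alpha_1\cdots\alpha_m|Z\ne0$ for all $m$.

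Finally, let $\U_l$ be the cover of $Z$ by the preimages of the $N_l+1$ standard affine charts of $\RP^{N_l}$. Suppose that the sequence $(\U_l)$ is inessential. By compactness, finitely many of the corresponding families $\V_1,\dots,\V_m$ cover $Z$. Then $\alpha_1\cdots\alpha_m|Z=0$ by Lemma~\ref{l:cup}, which contradicts (2). So $Z$ does not have property C.

\section{Proof of Corollary~\ref{cor}}\label{s:cor}

The argument is a version for covers of the construction in \cite{RSW}; compare \cite{Lev}, \cite{Pol96}. We keep the notation $Z$, $\U_l$, $f_r$, $I_j$ of the preceding section. Fix a countable base of $Z$ that is closed under finite unions. For an infinite set $E\subset\IN$, an {\em $E$-system} is a sequence $(\V_l)_{l\in E}$ of finite disjoint families of basic sets, almost all of the families being empty, such that each member of $\V_l$ lies in a member of $\U_l$. There are countably many $E$-systems.

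Every finite-dimensional closed set $K\subset Z$ is covered by some $E$-system. Indeed, if $\dim K\le n$, then $K$ is the union of $n+1$ finite disjoint families of arbitrarily small compact sets, and these sets can be slightly enlarged to basic sets.

Split $\IN$ into infinite sets $E_0,E_1,\dots$. For $r\ge1$ enumerate the $E_r$-systems as $(\V_l^j)_{l\in E_r}$, $j\in\IN$. For $l\in E_r$ put
$$\V_l=\{V\cap f_r^{-1}(I_j):j\in\IN,\ V\in\V_l^j\}.$$
This is a disjoint family of open sets, each lying in a member of $\U_l$. Let $Z'$ be the closed set of points of $Z$ not covered by the families $\V_l$, $l\notin E_0$. Since $(\U_l)$ is not inessential, no $E_0$-system covers $Z'$. So $Z'$ is infinite-dimensional and contains a nondegenerate continuum $Z''$. As a closed subset of $Z$, it is weakly infinite-dimensional.

Every compactum of positive dimension contains a nondegenerate continuum. So it remains to show that each nondegenerate continuum $K\subset Z''$ is infinite-dimensional. Choose $r$ such that $f_r(K)\supset[-1,1]$. If $K$ were finite-dimensional, it would be covered by the system $(\V^j_l)_{l\in E_r}$ for some $j$. Then a point of $K\cap f_r^{-1}(I_j)$ would lie outside $Z'$, a contradiction.

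\section{Proof of Theorem~\ref{t:corona}}\label{s:corona}

For each $k$ take the towers given by Lemma~\ref{l:tower}. Their dependence on $k$ is suppressed in the notation. Choose finite $1$-dense sets $X_k\subset\Gamma_1$ and $Y_k\subset K_1$. For a point $x$ of $X_k$ or $Y_k$, let $x_i$ be its image in $\Gamma_i$ or $K_i$. The bonding maps are $\frac12$-Lipschitz with $1$-dense images, so the images of $X_k$ and $Y_k$ are $2$-dense at every level.

For distinct points $x,y$ of $X_k$, or of $Y_k$, put
$$\rho(x,y)=\min\big(\{i\le k:d(x_i,y_i)\le1\}\cup\{k+1\}\big).$$
This defines a metric, since $\rho(x,z)\le1+\max\{\rho(x,y),\rho(y,z)\}$. Let $X=\bigsqcup_kX_k$ and $Y=\bigsqcup_kY_k$, where points of the $k$-th and $l$-th pieces are at distance $1+\max\{k,l\}$ for $k\ne l$. All balls in $X$ and $Y$ are finite, so both spaces are proper.

\begin{claim}\label{cl:asdim}
$\asdim(X)\le1$ and $\asdim(Y)=\infty$.
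\end{claim}

\begin{proof}
Fix $i>1$. Cover each $X_k$, $k\ge i$, by the preimages of the sets from Lemma~\ref{l:tower}(1), and add the finite set $\bigcup_{k<i}X_k$. All these sets have diameter $\le i$, and each ball of radius $i-1$ meets at most two of them. Hence $\asdim(X)\le1$.

Suppose that $\asdim(Y)\le n$, and choose $i$ with $t_i>n$. Take a cover $\U$ of $Y$ by sets of diameter $\le D$ such that each ball of radius $i+3$ meets at most $n+1$ of them. Fix $k\ge\max\{D,i+3\}$. For $U\in\U$ let $U'$ be the open $3$-neighborhood in $K_i$ of the image of $U\cap Y_k$. The sets $U'$ cover $K_i$. Each point lies in at most $n+1$ of them, because $d(x_i,y_i)<6$ implies $\rho(x,y)\le i+3$.

The image of $U'$ in $K_k$ has diameter $\le1+\frac68<2$. So $U'\cap M_i$ lies in an affine chart by Lemma~\ref{l:tower}(2). Using the barycentric subdivision of the nerve, refine the cover $\{U'\cap M_i\}$ of $M_i$ by a union of $n+1$ disjoint open families. Lemma~\ref{l:cup} now gives $\alpha^{n+1}|M_i=0$, which contradicts $\alpha^{t_i}|M_i\ne0$.
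\end{proof}

A {\em branch of level $i$} in the $k$-th pair of towers is a sequence $(r_k,r_{k-1},\dots,r_i)$ with $r_l\in R_l$ and $\dist(qr_{l-1},r_lp)\le1$ for $i<l\le k$. Summing a geometric series, we get
\begin{equation}\label{eq:branch}
\dist(q^{l-i}r_i,r_lp^{l-i})\le2\quad\mbox{for }i\le l\le k.
\end{equation}
By Lemma~\ref{l:tower}(3), a branch extends to a branch of any smaller positive level.

A {\em condition} $c$ assigns to each $k$ a branch $c(k)$ of some level $i(k)$, where $i(k)\to\infty$. We write $c'\le c$ if $c'(k)$ extends $c(k)$ for all but finitely many $k$. Every decreasing sequence $c_1\ge c_2\ge\cdots$ has a lower bound. To find one, choose $k_1<k_2<\cdots$ so that for $k\ge k_n$ the branch $c_n(k)$ has level $\ge n$ and extends $c_1(k),\dots,c_{n-1}(k)$. Then use $c_n(k)$ for $k_n\le k<k_{n+1}$.

Let $S(X)$ and $S(Y)$ be the sets of slowly oscillating functions on $X$ and $Y$ with values in $[0,1]$. We say that a condition $c$ {\em matches} functions $\varphi:X\to[0,1]$ and $\psi:Y\to[0,1]$ if there are functions $g_k:\Gamma_{i(k)}\to[0,1]$, with Lipschitz constants tending to zero, such that
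$$\max_{x\in X_k}|\varphi(x)-g_k(x_{i(k)})|\to0\quad\mbox{and}\quad\max_{y\in Y_k}|\psi(y)-g_k(r_{i(k)}(y_{i(k)}))|\to0.$$
Here $r_{i(k)}$ is the last term of $c(k)$. Matched functions are slowly oscillating, since $\rho(x,y)\le i(k)$ implies $d(x_{i(k)},y_{i(k)})\le1$. If $c$ matches $\varphi$ and $\psi$, then so does every $c'\le c$: compose $g_k$ with a power of $q$ and use (\ref{eq:branch}).

\begin{claim}\label{cl:dense}
For every condition $c$ and every function in $S(X)$ or $S(Y)$, some condition $c'\le c$ matches this function with a function on the other space.
\end{claim}

\begin{proof}
Let $\psi\in S(Y)$ and fix $i\ge2$. If $k\ge2i$ and $x,y\in Y_k$ satisfy $d(x_i,y_i)\le i$, then $\rho(x,y)\le2i$. So for all sufficiently large $k$ we have
$$|\psi(x)-\psi(y)|\le\tfrac1i+\tfrac1id(x_i,y_i)\quad\mbox{for all }x,y\in Y_k.$$
For such $k$ define $f:K_i\to[0,1]$ by
$$f(u)=\min\Big\{1,\ \min_{y\in Y_k}\big(\psi(y)+\tfrac1id(u,y_i)\big)\Big\}.$$
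This function is $\frac1i$-Lipschitz, and $|\psi(y)-f(y_i)|\le\frac1i$ for all $y\in Y_k$.

Now let $i=i'(k)$ tend to infinity so slowly that, for all large $k$, such a function $f$ exists and $i'(k)$ is at most the level of $c(k)$. Extend $c(k)$ to level $i$, and apply Lemma~\ref{l:tower}(3) to its last term and the function $i\cdot f$. We obtain $r'\in R_{i-1}$ and $g$. Append $r'$ to the branch and put $g_k=g/i$. Then $g_k$ is $\frac1i$-Lipschitz and $|\psi(y)-g_k(r'(y_{i-1}))|\le\frac3i$ on $Y_k$. The resulting condition matches $\psi$ with the function given on $X_k$ by $\varphi(x)=g_k(x_{i-1})$. The finitely many remaining values of $k$ play no role.

For $\varphi\in S(X)$ the same formula gives functions $g_k$ on $\Gamma_{i'(k)}$ directly. It suffices to extend $c(k)$ to level $i'(k)$ and to put $\psi(y)=g_k(r_{i'(k)}(y_{i'(k)}))$ on $Y_k$.
\end{proof}

For a finite tuple $\varphi$ of functions from $S(X)$, let $\check\varphi$ be the induced map of $\check X$ into a cube, and similarly for $Y$. Every continuous map from a corona to a finite-dimensional cube arises in this way.

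\begin{claim}\label{cl:image}
If a condition matches the tuples $\varphi=(\varphi_1,\dots,\varphi_n)$ and $\psi=(\psi_1,\dots,\psi_n)$ coordinatewise, then $\check\varphi(\check X)=\check\psi(\check Y)$.
\end{claim}

\begin{proof}
Let $g_k:\Gamma_{i(k)}\to[0,1]^n$ be the tuples of witnessing functions. The set $\check\varphi(\check X)$ consists of the cluster points of the sequence of sets $\varphi(X_k)$, and likewise for $\psi$. The sets $\{x_{i(k)}:x\in X_k\}$ and $\{r_{i(k)}(y_{i(k)}):y\in Y_k\}$ are $2$-dense in $\Gamma_{i(k)}$, and the Lipschitz constants of $g_k$ tend to zero. So both images coincide with the set of cluster points of the sequence $g_k(\Gamma_{i(k)})$.
\end{proof}

Now we compute the dimensions in ZFC. Recall that a compact Hausdorff space has dimension $\le n$ if and only if each of its continuous maps to $[0,1]^{n+1}$ can be uniformly approximated by maps missing the centre of the cube. Let $n=\dim(\check X)$. By Theorem~\ref{t:known}(1) and Claim~\ref{cl:asdim}, we have $n=\asdim(X)\le1$.

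Take $\psi\in S(Y)^{n+1}$ and $\varepsilon>0$. By Claim~\ref{cl:dense}, some condition matches $\psi$ with a tuple $\varphi$. Choose $\varphi'\in S(X)^{n+1}$ such that $\check\varphi'$ misses the centre and is $\varepsilon$-close to $\check\varphi$. A smaller condition also matches $\varphi'$ with a tuple $\psi'$. Claim~\ref{cl:image}, applied to $(\varphi,\varphi')$ and $(\psi,\psi')$, shows that $\check\psi'$ misses the centre and is $\varepsilon$-close to $\check\psi$. Thus $\dim(\check Y)\le n$. Since $\asdim(Y)\ne0$, Theorem~\ref{t:known}(2) gives
$$1\le\dim(\check Y)\le\dim(\check X)=\asdim(X)\le1.$$

Finally, assume CH. Then the set $S(X)\cup S(Y)$ has cardinality $\w_1$. Using Claim~\ref{cl:dense} at successor steps and lower bounds at limit steps, construct a decreasing sequence of conditions $(c_\xi)_{\xi<\w_1}$ such that every function in this set is matched by some $c_\xi$. Let $\mathcal M$ be the set of all pairs $(\varphi,\psi)$ matched by some $c_\xi$.

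The first coordinates of these pairs exhaust $S(X)$, so they define an embedding of $\check X$ into the cube $[0,1]^{\mathcal M}$. In the same way the second coordinates define an embedding of $\check Y$ into $[0,1]^{\mathcal M}$. Any finitely many pairs from $\mathcal M$ are matched by a single condition. By Claim~\ref{cl:image}, the two images therefore have the same projection to every finite subproduct. Being compact, they coincide. So $\check X$ and $\check Y$ are homeomorphic.

\end{document}
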